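\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools,esint}
\usepackage[T1]{fontenc}

\newcommand{\R}{{\mathbb R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\dif}{\,\mathrm{d}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator*{\osc}{osc}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{remark}
\newtheorem{openproblem}[proposition]{Open problem}
\numberwithin{equation}{section}

\title[The gradient of a $p$-superharmonic function]{The precise representative for the gradient of a $p$-superharmonic function}
\author{Claude}
\date{Autonomous unpublished manuscript}

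\begin{document}

\begin{abstract}
Given a $p$-superharmonic function $u$ in an open subset of $\R^d$, with $1<p<\infty$, we prove that the field $|\nabla u|^{p-2}\nabla u$ has Lebesgue points outside a set of zero $C^1$-harmonic capacity. We also show that its maximal function satisfies a weak $L^1$ estimate with respect to every measure of $(d-1)$-dimensional growth for which the Riesz transform is bounded in $L^2$. These consequences of cancellation in singular integrals thus persist for a nonlinear equation, where there is no kernel.
\end{abstract}

\maketitle

\section{Introduction}

Given $1<p<\infty$ and a $p$-superharmonic function $u$ in an open set $\Omega\subset\R^d$, $d\ge2$, we study the vector field
\[
V\vcentcolon=|\nabla u|^{p-2}\nabla u,
\]
where $\nabla u$ is the almost everywhere limit of $\nabla\min\{u,k\}$ as $k\to\infty$. This field is locally summable and
\[
-\Div V=m\quad\text{in }\Omega
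\]
for a nonnegative measure $m$, the Riesz measure of $u$; see \cite{HKM,KM}. We call $x$ a \emph{Lebesgue point} of $V$ if $\fint_{B_r(x)}|V-\widehat V(x)|\to0$ as $r\to0$ for some vector $\widehat V(x)$, the \emph{precise representative}. The remaining points form the exceptional set $\mathcal E(V)$. We write $n\vcentcolon=d-1$ throughout.

When $p=2$, Cuf\'i, Ponce and Verdera \cite{CPV} characterized the Lebesgue points by two conditions: $m$ has zero $n$-dimensional density, and its Riesz transform has a principal value. Building on \cite{MV,CV}, they deduced that compact subsets of $\mathcal E(V)$ are null for a capacity $\kappa=\kappa_{d-1}$. Here $\kappa(E)$ is the supremum of the total masses $\|\sigma\|$ of the finite nonnegative measures $\sigma$ on $E$ that vanish on sets of $\sigma$-finite $\cH^n$ measure and satisfy
\begin{equation}\label{eqRiesz}
\int\sup_{\epsilon>0}\biggl|\int_{|x-y|\ge\epsilon}\frac{x-y}{|x-y|^{d}}f(y)\dif\sigma(y)\biggr|^2\dif\sigma(x)\le\int|f|^2\dif\sigma
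\quad\text{for every }f\in L^2(\sigma).
\end{equation}
This capacity is comparable to the $C^1$-harmonic capacity \cite{RT}.

When $p\ne2$ there is no representation formula. Its usual substitute is the gradient potential theory of Duzaar and Mingione \cite{DM} and Kuusi and Mingione \cite{KuM}. For $p\ge2$ it shows that $x$ is a Lebesgue point of the gradient whenever
\begin{equation}\label{eqAbsolute}
\int_0^1\frac{m(B_r(x))}{r^{n}}\frac{\dif r}{r}<\infty .
\end{equation}
In the linear case, \eqref{eqAbsolute} means that the Riesz transform converges absolutely, so this criterion takes no account of cancellation. Our main result is that the full conclusion of the linear theory holds for every $p$.

\begin{theorem}\label{theoremLebesgue}
Let $1<p<\infty$ and let $u$ be $p$-superharmonic in $\Omega$. Then $\kappa(E)=0$ for every compact set $E\subset\mathcal E(V)$.
\end{theorem}

For example, let $m$ be the natural measure on a planar corner Cantor set whose squares of generation $k$ have side length comparable to $k^{b}4^{-k}$, with $1/2<b\le1$. Condition \eqref{eqAbsolute} fails at every point of $\supp m$. However, a multiple of $m$ is allowed in the definition of $\kappa$; see Section~5 of \cite{CPV}. Hence $m$-almost every point is a Lebesgue point of $V$, whatever the value of $p$.

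The theorem has a quantitative counterpart, in which $\sigma$ need not be doubling or rectifiable.

\begin{theorem}\label{theoremWeak}
Let $\sigma$ be a finite nonnegative measure that satisfies \eqref{eqRiesz} and $\sigma(B_r(x))\le r^n$ for all $x$ and $r$. If $u\ge0$ is $p$-superharmonic in $B_{4R}$, then, for every $t>0$,
\[
\sigma\biggl(\Bigl\{x\in B_R:\sup_{r\le R}\fint_{B_r(x)}|V|>t\Bigr\}\biggr)\le\frac{C}{t}\,R^{d-p}\Bigl(\inf_{B_R}u\Bigr)^{p-1},
\]
for some constant $C>0$ depending on $d$ and $p$.
\end{theorem}

\begin{corollary}\label{corollaryWeak}
Let $\sigma$ be as above and $1<p<d$. If $u$ is $p$-superharmonic in $\R^d$ and $\inf u=0$, then, for every $t>0$,
\[
\sigma\biggl(\Bigl\{x\in\R^d:\sup_{r>0}\fint_{B_r(x)}|\nabla u|^{p-1}>t\Bigr\}\biggr)\le\frac{C}{t}\,\|m\|.
\]
\end{corollary}

Indeed, there is a point $x\in B_R$ with $m(B_r(x))\le C\|m\|\min\{1,(r/R)^d\}$ for all $r$. The Wolff potential estimate of \cite{KM} gives $u(x)^{p-1}\le C\|m\|R^{p-d}$, and one lets $R\to\infty$. For $p=2$, Corollary~\ref{corollaryWeak} is a form of the non-doubling weak $(1,1)$ inequality of Nazarov, Treil and Volberg \cite{NTV}.

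Assumption \eqref{eqRiesz} enters only through its geometric content. For a finite nonnegative measure $\sigma$, set
\[
\theta_\sigma(x,r)\vcentcolon=\frac{\sigma(B_r(x))}{r^n},\qquad
\beta_\sigma(x,r)^2\vcentcolon=\inf_L\frac1{r^{n+2}}\int_{B_r(x)}\dist(y,L)^2\dif\sigma(y),
\]
where $L$ runs over all hyperplanes, and
\[
J_\sigma(x)\vcentcolon=\int_0^\infty\beta_\sigma(x,r)^2\,\theta_\sigma(x,r)\frac{\dif r}{r}.
\]
We say that $\sigma$ is a \emph{Jones--Wolff measure} if $\theta_\sigma\le1$ everywhere and $J_\sigma\le1$ $\sigma$-almost everywhere. This property passes to smaller measures and to the rescalings $r^{-n}\sigma(x+r\,\cdot)$. Invertible linear maps preserve it up to a constant factor. We use the following theorem of D\k{a}browski and Tolsa \cite{DT,T21}, due to Azzam and Tolsa \cite{AT} in the plane: \emph{if $\theta_\sigma\le1$ and \eqref{eqRiesz} holds, then $\int J_\sigma\dif\sigma\le C\|\sigma\|$.} Applying it to $\sigma\lfloor_E$ and using Chebyshev's inequality, one sees that for such $\sigma$
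\begin{equation}\label{eqDT}
\text{each Borel set $E$ carries a Jones--Wolff measure $\sigma'\le\sigma$ with $\|\sigma'\|\ge c\,\sigma(E)$.}
\end{equation}

The proofs proceed as follows. In Section~\ref{sectionAlpha} we show that the $\alpha$-numbers of a Jones--Wolff measure are square summable. Tolsa \cite{T09} introduced these numbers and proved this for uniformly rectifiable measures. In Section~\ref{sectionSlopes} we estimate the gradient of a solution with respect to its \emph{own} Riesz measure. The stress-energy tensor plays there the role that antisymmetry of the kernel has in the martingale argument of Mattila and Verdera \cite{MV}; the linear estimate is due to Girela-Sarri\'on \cite{GS}. In Section~\ref{sectionTouching} we pass to a measure unrelated to the equation. As duality is not available, we use a sequence of obstacle problems. Sections~\ref{sectionWeak} and~\ref{sectionLebesgue} deal with the $p$-Laplacian.

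Our arguments need $m$ to be nonnegative, and we do not prove a converse to Theorem~\ref{theoremLebesgue}.

\begin{openproblem}
Let $p\neq2$. Does Theorem~\ref{theoremLebesgue} hold for solutions with signed measure data? Is every compact set $E$ with $\kappa(E)=0$ contained in $\mathcal E(V)$ for some $p$-superharmonic function?
\end{openproblem}

We write $X\lesssim Y$ when $X\le CY$. In Sections~\ref{sectionAlpha}--\ref{sectionTouching} the constants depend only on $d$, unless a subscript indicates otherwise. Minimizers depending on parameters are chosen measurably.

\section{The distance to flat measures}\label{sectionAlpha}

Let $\nu$ be a Jones--Wolff measure and $\theta=\theta_\nu$. A \emph{flat measure at $x$} is a measure $\lambda=\rho\,\cH^n\lfloor_L$, where $\rho\ge0$ and $L$ is a hyperplane through $x$. We set
\[
D_{x,r}(\nu,\lambda)\vcentcolon=\frac1{r^{d}}\sup_\psi\Bigl|\int\psi\dif(\nu-\lambda)\Bigr|,\qquad
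\alpha(x,r)\vcentcolon=\min_{\lambda\text{ flat at }x}D_{x,r}(\nu,\lambda),
\]
where $\psi$ runs over the $1$-Lipschitz functions that vanish outside $B_r(x)$. Let $\lambda_{x,r}$ be a minimizer and $\rho_{x,r}$ its density. Then $\alpha(x,r)+\rho_{x,r}\lesssim\theta(x,r)$, and $\alpha(x,r')\le(r/r')^d\alpha(x,r)$ for $r'\le r$.

For two flat measures at $x$, with densities $\rho,\rho'$ and unit normals $e,e'$, the distance $D_{x,r}$ is independent of $r$ and comparable to $\min_\pm|\rho e\pm\rho'e'|$. For the lower bound one tests with a radial cutoff and with its product by $\dist(\cdot,L)$.

\begin{proposition}\label{propositionAlpha}
For every Jones--Wolff measure $\nu$,
\[
\int\!\!\int_0^\infty\alpha(x,r)^2\frac{\dif r}r\dif\nu(x)\lesssim\|\nu\|.
\]
\end{proposition}

We first center the $\beta$-numbers. Let
\[
b(x,r)^2\vcentcolon=\theta(x,r)\min_{L\ni x}\frac1{r^{n+2}}\int_{B_r(x)}\dist(y,L)^2\dif\nu(y).
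\]
Let $B$ be a ball of radius $r$ and $L$ a best hyperplane for $\nu$ in $2B$. Using the hyperplanes parallel to $L$, we get
\[
\int_Bb(x,r)^2\dif\nu\lesssim\frac{\nu(2B)^2}{r^{2n+2}}\int_{2B}\dist(y,L)^2\dif\nu\lesssim\int_{2B}\beta_\nu(x,4r)^2\theta(x,4r)\dif\nu.
\]
Summing over a cover of $\R^d$ by such balls gives
\begin{equation}\label{eqb}
\int\!\!\int_0^\infty b(x,r)^2\frac{\dif r}r\dif\nu(x)\lesssim\|\nu\|.
\end{equation}

We next control the distribution of mass along the hyperplane. Let $0<\epsilon<1/100$. Fix a smooth radial probability density $q$ on $\R^n$ that is positive exactly in $B_4$, and let subscripts denote $L^1$-normalized dilations. The infinite convolution $k\vcentcolon=q*q_\epsilon*q_{\epsilon^2}*\cdots$ is smooth, radial and supported in $B_8$, and $k=q*k_\epsilon$. Given $x$ and $r$, let $L$ be optimal for $b(x,17r)$, let $\pi$ be the orthogonal projection onto $L$, and let $\omega$ be the image of $\nu\lfloor_{B_{17r}(x)}$ under $\pi$. Define
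\[
s(x,r)^2\vcentcolon=\min_{\rho\ge0}\fint_{L\cap B_{3r}(x)}|k_{\epsilon r}*\omega-\rho|^2\dif\cH^n,
\]
where the convolution is taken in $L$.

\begin{lemma}\label{lemmas}
One has $\displaystyle\int\!\!\int_0^\infty s(x,r)^2\frac{\dif r}r\dif\nu(x)\le C_\epsilon\|\nu\|$.
\end{lemma}

\begin{proof}
For a finite measure $\omega\ge0$ on $\R^n$, put $f=k_\epsilon*\omega$ and $\bar f=k*\omega=q*f$. Expanding the product shows that
\[
\int f^3-\int\bar f^3=\iint q(v-w)\bigl(f(w)-\bar f(v)\bigr)^2\bigl(f(w)+2\bar f(v)\bigr)\dif w\dif v=\int Z_\omega\dif\omega,
\]
where
\[
Z_\omega(x)\vcentcolon=\iint q(v-w)\bigl(f(w)-\bar f(v)\bigr)^2\bigl(k_\epsilon(w-x)+2k(v-x)\bigr)\dif w\dif v.
\]
We can write $Z_\omega(x)=\iint K(x,y,z)\dif\omega(y)\dif\omega(z)$ with a smooth kernel $K$. Let
\[
H(x,y,z)\vcentcolon=\int k(w-x)k(w-y)k(w-z)\dif w,\qquad H^r\vcentcolon=r^{-2n}H(\cdot/r).
\]
Since $\omega$ is arbitrary, the symmetrization of $K$ satisfies $K^{\mathrm{sym}}=H^\epsilon-H$.

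Both $K$ and $H$ are invariant under the isometries of $\R^n$. By Schwarz's theorem \cite{Sch}, a smooth $O(n)$-invariant function on $\R^n\times\R^n$ is a smooth function of the three inner products. Thus $K$ and $H$ are smooth functions of the squared mutual distances of $x,y,z$. We may take these functions to vanish when one of the distances is at least $17$. We use them to define $K$ and $H$ on triples of points of $\R^d$.

Take $r=1$, and $L,\pi,\omega$ as in the definition of $s(x,1)$. Put $h=\dist(\cdot,L)$. The projection $\pi$ changes the squared mutual distances of $x,y,z$ by at most $2(h(y)^2+h(z)^2)$. Hence, for $y,z\in B_{17}(x)$,
\[
|K(x,y,z)-K(x,\pi y,\pi z)|+|(K^{\mathrm{sym}}-H^\epsilon+H)(x,y,z)|\le C_\epsilon\bigl(h(y)^2+h(z)^2\bigr).
\]
Moreover $Z_\omega(x)\ge c\,s(x,1)^2$, as one sees by keeping only $|v-x|\le1/2$ and $|w-x|\le3$ in the integral. We integrate with respect to $\nu$ in the three variables and rescale. With $Y(r)\vcentcolon=\iiint H^r\dif\nu\dif\nu\dif\nu$, this gives
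\[
c\int s(x,r)^2\dif\nu\le Y(\epsilon r)-Y(r)+C_\epsilon\int b(x,17r)^2\dif\nu.
\]
As $\theta\le1$, we have $|Y|\le C_\epsilon\|\nu\|$. The terms in $Y$ telescope upon integration against $\dif r/r$, and we conclude by \eqref{eqb}.
\end{proof}

\begin{lemma}\label{lemmaAlpha}
Let $\Gamma(x,r)\vcentcolon=s(x,r)+b(x,17r)$. For every $x\in\supp\nu$,
\[
\alpha(x,r)\le C_\epsilon\Gamma(x,r)+C\epsilon\fint_{B_{2r}(x)}\alpha(y,20\epsilon r)\dif\nu(y),
\]
where $C$ does not depend on $\epsilon$.
\end{lemma}

\begin{proof}
We take $x=0$, $r=1$ and keep the notation $L,\pi,\omega,h$. Let $\rho$ be optimal for $s=s(0,1)$. We have $\int_{B_{17}}h\dif\nu\lesssim\Gamma$ by the Cauchy--Schwarz inequality, and $\nu(B_2)\lesssim\rho+s$. There is nothing to prove if $\rho\le C_\epsilon\Gamma$, so we assume the opposite, with $C_\epsilon$ large. For $w\in L\cap B_{3/2}$,
\[
c\rho\epsilon^n-Cs\le\int_{L\cap B_\epsilon(w)}k_\epsilon*\omega\le\nu(B_{10\epsilon}(w))+\frac1\epsilon\int_{B_{17}}h\dif\nu,
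\]
and therefore
\begin{equation}\label{eqLower}
\nu(B_{10\epsilon}(w))\gtrsim\epsilon^n\nu(B_2).
\end{equation}

Let $\psi$ be $1$-Lipschitz and vanish outside $B_1$, and let $\psi_0=\psi|_L$. Then
\[
\int\psi\dif\nu-\rho\int_L\psi\dif\cH^n=\int(\psi_0-k_\epsilon*\psi_0)\dif\omega+O(\Gamma).
\]
On $L$ we have $\psi_0-k_\epsilon*\psi_0=\Div\Psi$, where
\[
\Psi(w)\vcentcolon=\int\!\!\int_0^1z\,\psi_0(w-tz)\,k_\epsilon(z)\dif t\dif z.
\]
Since $k$ is even, $|\Psi|\lesssim\epsilon^2$; also $|\nabla\Psi|\lesssim\epsilon$. Take a smooth partition of unity $(\eta_i)$ on $\supp\Psi$, subordinate to balls $B_\epsilon(w_i)$ centered on a grid in $L\cap B_{3/2}$. The functions $g_i\vcentcolon=\Div(\eta_i\Psi)$ are $C$-Lipschitz and have integral zero. Let $\zeta\ge0$ be a Lipschitz cutoff equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and set
\[
G_i(y)\vcentcolon=g_i(\pi y)\,\zeta(h(y)/\epsilon),\qquad h_i(y)\vcentcolon=h(y)\,\zeta(|y-w_i|/5\epsilon).
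\]
These are $C$-Lipschitz functions that vanish outside $B_{10\epsilon}(w_i)$, and
\[
\sum_i\Bigl|\int g_i\dif\omega-\int G_i\dif\nu\Bigr|+\sum_i\int h_i\dif\nu\lesssim\int_{B_{17}}h\dif\nu\lesssim\Gamma.
\]

Every flat measure $\lambda$ satisfies $|\int G_i\dif\lambda|\lesssim\int h_i\dif\lambda$. To see this, we may assume that its hyperplane $L'$ meets $B_{3\epsilon}(w_i)$. If $h\le c\epsilon$ on the disc $L'\cap B_{5\epsilon}(w_i)$, with $c$ small, then $\int G_i\dif\lambda$ is a multiple of $\int g_i=0$. Otherwise the mean of $h$ on this disc is $\gtrsim\epsilon$, while $|G_i|\lesssim\epsilon$.

Taking $\lambda=\lambda_{y,20\epsilon}$ with $y\in B_{10\epsilon}(w_i)$, we deduce that
\[
\Bigl|\int G_i\dif\nu\Bigr|\lesssim\int h_i\dif\nu+\epsilon^d\alpha(y,20\epsilon).
\]
It remains to average in $y$ with respect to $\nu$, use \eqref{eqLower} and sum over $i$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{propositionAlpha}]
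Covering $B_R(y)$ by balls of radius $R/2$, one finds $\int_{B_R(y)}\nu(B_R(x))^{-1}\dif\nu(x)\lesssim1$. Thus averaging over balls of a fixed radius is bounded in $L^2(\nu)$. For $\epsilon$ small, Lemma~\ref{lemmaAlpha} yields
\[
\|\alpha(\cdot,r)\|_{L^2(\nu)}\le C_\epsilon\|\Gamma(\cdot,r)\|_{L^2(\nu)}+\tfrac12\|\alpha(\cdot,20\epsilon r)\|_{L^2(\nu)}.
\]
Since $\alpha$ is bounded, we may iterate indefinitely. The conclusion follows from Minkowski's inequality in $L^2(\dif r/r)$, \eqref{eqb} and Lemma~\ref{lemmas}.
\end{proof}

\section{The slopes of a solution with respect to its own measure}\label{sectionSlopes}

For $0<\delta\le1/2$, let $\mathcal F_\delta$ be the class of $F\in C^3(\R^d)$ with $|D^2F-I|\le\delta$ and $|D^3F|\le\delta$. We write $a=\nabla F$. In this section $\nu$ is a Jones--Wolff measure and $\varphi\in W^{1,2}(B_1)$ satisfies
\[
-\Div a(\nabla\varphi)=\nu\quad\text{in }B_1.
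\]
Let $\ex(x,r)$ be the minimum of $r^{-1}\sup_{B_r(x)}|\varphi-\ell|$ over affine functions $\ell$. The \emph{slope} $\xi(x,r)$ is the gradient of a minimizer.

We begin with some consequences of the classical theory \cite{GT,LSW}. Given $B_r(x)\subset B_1$, the \emph{replacement} $\varphi_0$ of $\varphi$ solves $\Div a(\nabla\varphi_0)=0$ in this ball, with the boundary values of $\varphi$. The difference $\varphi-\varphi_0$ is the Green potential of $\nu$ for a uniformly elliptic linear operator. The bounds for its Green function give
\begin{equation}\label{eqGreen}
0\le(\varphi-\varphi_0)(y)\lesssim\int_0^{4r}\frac{\nu(B_t(y)\cap B_r(x))}{t^n}\dif t,\qquad\int_{B_r(x)}|\nabla(\varphi-\varphi_0)|\lesssim r\,\nu(B_r(x)).
\end{equation}
The first integrand is at most $\min\{1,\theta(x,r)(r/t)^n\}$, so $\varphi-\varphi_0\lesssim r\,\theta(x,r)^{1/d}$. By the interior $C^{1,\gamma}$ estimate for $\varphi_0$, the function $\varphi$ is continuous and, for a fixed $\eta\in(0,1)$,
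\begin{equation}\label{eqDecay}
\ex(x,\eta r)\le\tfrac12\ex(x,r)+C\theta(x,r)^{1/d}.
\end{equation}
Hence, after decreasing $\gamma>0$ if necessary,
\begin{equation}\label{eqZygmund}
\ex(x,r)\le C_0\bigl(1+r^\gamma\sup\nolimits_{B_1}|\varphi|\bigr)\quad\text{for }x\in B_{3/4},\ r\le1/4.
\end{equation}
We fix $M\vcentcolon=4C_0$, which is independent of $\delta$, and assume from now on that $|\varphi|\le M$. Then $|\xi(x,1/4)|\lesssim1$, and $|\xi(x,r)-\xi(y,r')|\lesssim1$ when $|x-y|\le r$ and $r'$ is comparable to $r$.

Given $\Lambda\ge8$, we call $r=\Lambda^{-j}$ a \emph{doubling radius} of a measure $\sigma$ at $x$ if
\[
0<\sigma(B_r(x))\le\Lambda^{d+1}\sigma(B_{r/\Lambda}(x)).
\]
There are arbitrarily small doubling radii at $\sigma$-almost every point. We take $\Lambda=8$ until Section~\ref{sectionWeak}. If $\theta_\sigma\le1$ and there is no doubling radius in $(r',r)$, then $\theta_\sigma(x,t)\lesssim t/r$ for $r'\le t\le r$. If also $\nu\le\sigma$, summation of \eqref{eqDecay} gives
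\begin{equation}\label{eqNonDoubling}
|\xi(x,r)-\xi(x,r')|\lesssim1.
\end{equation}

The purpose of this section is to prove the following

\begin{proposition}\label{propositionOwn}
There exists $\delta=\delta(d)>0$ such that, if $F\in\mathcal F_\delta$, then for every $t>0$,
\[
\nu\Bigl(\bigl\{x\in B_{1/2}:\sup_{r\le1/4}|\xi(x,r)|>t\bigr\}\Bigr)\lesssim\frac{\|\nu\|}{t^2}.
\]
\end{proposition}

Until its proof is complete, $x\in B_{3/4}\cap\supp\nu$ and $r\le1/100$. Set
\[
\bar\alpha(y,r)\vcentcolon=\sum_{j\ge0}2^{-j}\alpha(y,2^{1-j}r),\qquad
\tau(x,r)\vcentcolon=\alpha(x,4r)+\fint_{B_r(x)}\bar\alpha(y,r)\dif\nu(y).
\]
Both quantities are $\lesssim1$. By Proposition~\ref{propositionAlpha}, the sums of their squared $L^2(\nu)$ norms along a geometric sequence of radii are $\lesssim\|\nu\|$, provided its ratio is at most $1/2$. In the proofs of the lemmas below we rescale so that $(x,r)=(0,1)$ and omit these arguments.

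\begin{lemma}\label{lemmaNegative}
After this rescaling, let $\chi\in C_c^\infty(B_1)$ be a fixed cutoff equal to $1$ on $B_{3/4}$. Then $\|\chi(\nu-\lambda)\|_{W^{-1,2}(\R^d)}^2\lesssim\theta\tau$.
\end{lemma}

\begin{proof}
Write $\lambda=\rho\,\cH^n\lfloor_L$, $h=\dist(\cdot,L)$ and $\varsigma=\chi(\nu-\lambda)$. Let $G$ be the kernel of $(1-\Delta)^{-1}$. The single layer potential $G*(\chi\lambda)$ has $W^{1,\infty}$ norm $\lesssim\rho$. Thus
\[
\|\varsigma\|_{W^{-1,2}}^2=\int G*\varsigma\dif\varsigma=\int(G*\varsigma)\chi\dif\nu+O(\rho\alpha).
\]
For $y\in B_1$, let $\lambda^y$ be the translate of $\lambda$ that passes through $y$. Replacing $\lambda$ by $\lambda^y$ changes $G*\varsigma(y)$ by $O(\rho h(y))$. Comparing the optimal flat measures at $y$ at consecutive scales, we get
\[
D_{y,2^{1-j}}(\nu,\lambda^y)\lesssim\rho h(y)+\alpha(0,4)+\sum_{i=0}^j\alpha(y,2^{1-i}).
\]
The kernel $G$ is radially decreasing and $|\nabla G(z)|\lesssim|z|^{-n}$. By truncation we can write it in $B_2$ as a constant plus $\sum_{j\ge0}G_j$, where $G_j$ is $C2^{jn}$-Lipschitz and vanishes outside $B_{2^{1-j}}$. Hence
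\[
|G*\varsigma(y)|\lesssim\rho h(y)+\sum_{j\ge0}2^{-j}D_{y,2^{1-j}}(\nu,\lambda^y)\lesssim\rho h(y)+\alpha(0,4)+\bar\alpha(y,1).
\]
We integrate against $\chi\nu$, using $\int h\chi\dif\nu\lesssim\alpha$ and $\rho\lesssim\theta$.
\end{proof}

The solutions that correspond to flat measures are the \emph{roofs}
\[
U(y)=U(x)+c\cdot(y-x)-k\,|e\cdot(y-x)|,\qquad|e|=1.
\]
Put $\bk=ke$ and $f(s)=e\cdot D^2F(c+s\bk)e$. Then $-\Div a(\nabla U)=\rho\,\cH^n\lfloor_L$ with $L=x+e^\perp$, and we attach to $U$ a weighted mean gradient $g$:
\begin{equation}\label{eqRoof}
\rho e=\bk\int_{-1}^1f(s)\dif s,\qquad g\vcentcolon=c+\bk\,\frac{\int_{-1}^1sf(s)\dif s}{\int_{-1}^1f(s)\dif s}.
\end{equation}
For $|\bk|\lesssim1$, the map $(c,\bk)\mapsto\rho e-2\bk$ is $C\delta$-Lipschitz. So, for $\delta$ small and $\rho\lesssim1$, both $\bk$ and $g$ are Lipschitz functions of $(c,\rho e)$. Note that $g$ is unchanged when $e$ is replaced by $-e$.

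Let $A(x,r)$ be the minimum of $r^{-1}\fint_{B_r(x)}|\varphi-U|$ over the roofs with $-\Div a(\nabla U)=\lambda_{x,r}$. Let $g(x,r)$ be the vector attached to a minimizer, and put $W\vcentcolon=A+\tau$. By \eqref{eqZygmund}, $W\lesssim1$ and $|g-\xi|\lesssim1$.

We now linearize the equation at the optimal roof $U$, after rescaling. The function $w=\varphi-U$ solves a uniformly elliptic linear equation with datum $\nu-\lambda$. Lemma~\ref{lemmaNegative} and the interior energy estimate give
\begin{equation}\label{eqEnergy}
\int_{B_{1/2}}|\nabla w|^2\lesssim A^2+\theta\tau.
\end{equation}
The matrix $\mathbb A=D^2F(\nabla U)$ is constant on each side of $L$, and
\[
-\Div(\mathbb A\nabla w)=\nu-\lambda+\Div Q,\qquad|Q|\lesssim\delta\min\{|\nabla w|,|\nabla w|^2\}.
\]
We use the interior estimate for such transmission problems \cite[Theorem~1.1]{LN}. If $-\Div(\mathbb A\nabla G)=f_0-\Div Z$, where $f_0$ is bounded and $Z$ is Lipschitz on each side of $L$, then $G$ is locally $C^{1,\gamma}$ up to $L$ on each side. Its norm is controlled by those of $f_0$ and $Z$ and by $\|G\|_{L^2}$.

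Take $\chi'\in C_c^\infty(B_{1/2})$ equal to $1$ on $B_{1/3}$, and define $w_1\in W_0^{1,2}(B_1)$ by
\[
\int\mathbb A\nabla w_1\cdot\nabla G=\int\chi'G\dif(\nu-\lambda)-\int Q\cdot\nabla(\chi'G)\quad\text{for every }G\in W^{1,2}_0(B_1).
\]
Choose for $G$ the solution with data $f_0,Z$ of norm at most one. It is Lipschitz in $B_{1/2}$, so \eqref{eqEnergy} yields
\begin{equation}\label{eqDuality}
\Bigl|\int f_0w_1+\int Z\cdot\nabla w_1\Bigr|\lesssim\alpha+\delta(A^2+\theta\tau)\lesssim\tau+\delta A.
\end{equation}
In particular $\|w_1\|_{L^1}\lesssim\tau+\delta A$. The function $w_2=w-w_1$ satisfies $\Div(\mathbb A\nabla w_2)=0$ in $B_{1/3}$ and has $L^1$ norm $\lesssim W$. Its piecewise $C^{1,\gamma}$ norm in $B_{1/4}$ is therefore $\lesssim W$.

\begin{lemma}\label{lemmaDecay}
There are $\vartheta\in(0,1/4)$ and $\delta>0$ such that $A(x,\vartheta r)\le\frac12A(x,r)+C\tau(x,r)$.
\end{lemma}

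\begin{proof}
Let $P$ be the piecewise affine Taylor polynomial of $w_2$ at $0$. It is continuous, $\Div(\mathbb A\nabla P)=0$ and $|\nabla P|\lesssim W$. Thus $U+P$ is a roof whose measure has density $\rho+O(\delta W^2)$ on $L$. Changing its coefficient $k$ by $O(\delta W^2)$ restores the density $\rho$. A further change of $\bk$ of size $C_\vartheta\alpha$ produces a roof with measure $\lambda_{0,\vartheta}$. Consequently,
\[
A(0,\vartheta)\le C_\vartheta\|w_1\|_{L^1}+C\vartheta^\gamma W+C\delta W^2+C_\vartheta\alpha\le(C\vartheta^\gamma+C_\vartheta\delta)A+C_\vartheta\tau.
\]
We choose $\vartheta$ and then $\delta$.
\end{proof}

We fix these constants, and set $r_l=\vartheta^l/100$ and $W_l=W(\cdot,r_l)$. The lemma implies
\begin{equation}\label{eqSquare}
\sum_{l\ge0}\int_{B_{3/4}}\bigl(W_l^2+\bar\alpha(\cdot,r_l)^2\bigr)\dif\nu\lesssim\|\nu\|.
\end{equation}

\begin{lemma}\label{lemmaNeighbours}
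If $x,y\in B_{3/4}\cap\supp\nu$ and $|x-y|\le r_l/4$, then
\[
|g(x,r_l)-g(y,r_{l+1})|\lesssim W_l(x)+W_l(y)+W_{l+1}(y).
\]
\end{lemma}

\begin{proof}
Rescale so that $r_l=1$, and let $\alpha_0=\alpha(x,1)+\alpha(y,1)$. Write $\lambda=\lambda_{x,1}=\rho\,\cH^n\lfloor_L$. We have $D_{y,1/2}(\lambda,\lambda_{y,1})\lesssim\alpha_0$. We test with a cutoff equal to $1$ on $B_{1/3}(y)$ and with its product by $\dist(\cdot,L)$. This gives $\rho\lesssim\rho_{y,1}+\alpha_0$ and $\rho_{y,1}\dist(y,L)\lesssim\alpha_0$. Hence $\rho\dist(y,L)\lesssim\alpha_0$.

Translating $L$ so that it contains $y$ therefore changes both $\lambda$ and the optimal roof at $(x,1)$ by $O(\alpha_0)$. The two roofs to be compared are now centered at $y$. Up to sign, their vectors $\rho e$ differ by $O(\alpha_0)$. Taking odd parts with respect to $y$ in $B_\vartheta(y)$ shows that their vectors $c$ differ by $O(\alpha_0+A(x,1)+A(y,\vartheta))$. As $g$ is Lipschitz in $(c,\rho e)$, we are done.
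\end{proof}

The cancellation comes from the stress-energy tensor $T(\zeta)\vcentcolon=\zeta\otimes a(\zeta)-F(\zeta)I$. For $\psi\in C_c^\infty(B_1)$, let
\[
\cT(\psi)\vcentcolon=\int T(\nabla\varphi)\nabla\psi=\int\bigl(a(\nabla\varphi)\cdot\nabla\psi\bigr)\nabla\varphi-F(\nabla\varphi)\nabla\psi.
\]
If $\varphi$ is $W^{2,2}$ near $\supp\psi$, integration by parts gives $\cT(\psi)=\int\psi\nabla\varphi\dif\nu$. In particular, $\cT$ vanishes on any open set that $\nu$ does not charge.

\begin{lemma}\label{lemmaStress}
Let $B$ be a ball of radius $r/100$ with $x\in4B$. If $\psi\in C_c^\infty(B)$ and $|D^j\psi|\le r^{-j}$ for $j\le2$, then
\[
\Bigl|\cT(\psi)-g(x,r)\int\psi\dif\nu\Bigr|\lesssim W(x,r)\,\nu(4B)+\int_{4B}\bar\alpha(y,r)\dif\nu(y).
\]
\end{lemma}

\begin{proof}
Let $c$ be the vector of the optimal roof $U$. Replace $\varphi$ by $\varphi-c\cdot y$ and $F(\zeta)$ by $F(c+\zeta)-F(c)-a(c)\cdot\zeta$. By the equation and an integration by parts, this subtracts $c\int\psi\dif\nu$ from $\cT(\psi)$, and it subtracts $c$ from $g$. We may thus assume that $c=0$, $F(0)=0$ and $a(0)=0$. Then $|g|+|\nabla U|\lesssim\theta$ and, for $|\zeta|\lesssim1$ and every $z$,
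\begin{equation}\label{eqTaylor}
|DT(\zeta)|\lesssim|\zeta|,\qquad|T(\zeta+z)-T(\zeta)-DT(\zeta)z|\lesssim|z|^2.
\end{equation}
Let $C_1$ be a large constant, fixed below.

Assume first that $A\le\theta\le C_1\nu(4B)$. With the notation of \eqref{eqRoof}, the derivative of $s\mapsto T(c+s\bk)e$ is $kf(s)(c+s\bk)$. Hence
\[
\int T(\nabla U)\nabla\psi=g\int\psi\dif\lambda=g\int\psi\dif\nu+O(\theta\alpha).
\]
We expand $T(\nabla U+\nabla w)$ by \eqref{eqTaylor}. Each component of the linear term has the form $\int Z\cdot\nabla w$, where $Z$ is supported in $B_{1/4}$ and has piecewise Lipschitz norm $\lesssim\theta$. By \eqref{eqDuality} and the bound for $w_2$, it is $\lesssim\theta W$. By \eqref{eqEnergy}, the remainder is $\lesssim A^2+\theta\tau\le\theta W$. This proves the lemma in the first case.

In the remaining case, we claim that
\begin{equation}\label{eqLight}
\theta\lesssim A+\alpha(y,2)\quad\text{for every }y\in2B.
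\end{equation}
This is clear if $\theta<A$. Otherwise $\nu(4B)<\theta/C_1$, and testing with cutoffs gives
\[
\theta\lesssim\rho_{y,2}+\alpha(y,2)\lesssim\nu(4B)+\alpha(y,2).
\]
The claim follows once $C_1$ is large.

Let $\varphi_0$ be the replacement of $\varphi$ in $2B$. By \eqref{eqEnergy} and the interior gradient bound, $|\nabla\varphi_0|\lesssim\theta+W$ in $B$. For $y\in2B$, comparison of flat measures at consecutive scales gives $\theta(y,2^{-j})\lesssim\theta+\sum_{i\le j}\alpha(y,2^{1-i})$ for $j\ge2$. Thus, by \eqref{eqGreen},
\[
\int_{2B}|\nabla(\varphi-\varphi_0)|^2\lesssim\int_{2B}(\varphi-\varphi_0)\dif\nu\lesssim\int_{2B}\bigl(\theta+\bar\alpha(y,1)\bigr)\dif\nu(y),
\]
and $\int_{2B}|\nabla(\varphi-\varphi_0)|\lesssim\nu(2B)$. Since $\int T(\nabla\varphi_0)\nabla\psi=0$, we deduce from \eqref{eqTaylor} that
\[
|\cT(\psi)|+\Bigl|g\int\psi\dif\nu\Bigr|\lesssim\int_{2B}\bigl(\theta+W+\bar\alpha(y,1)\bigr)\dif\nu(y).
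\]
We conclude by \eqref{eqLight}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{propositionOwn}]
Fix $\chi\in C_c^\infty(B_{2/3})$ with $0\le\chi\le1$ and $\chi=1$ on $B_{5/8}$. For each $l\ge1$, take a smooth nonnegative partition of unity $(\psi_i)_{i\in I_l}$ on $\supp\chi$, subordinate to balls $B^i$ of radius $r_l/100$ centered on a grid. If $\nu(4B^i)>0$, choose $x_i\in4B^i\cap\supp\nu$ at which $W_{l-1}^2+W_l^2$ does not exceed its $\nu$-mean on $4B^i$, and put $g_i=g(x_i,r_l)$. Otherwise put $g_i=0$. Define
\[
Y_l\vcentcolon=\sum_{i\in I_l}\Bigl(2g_i\cdot\cT(\chi\psi_i)-|g_i|^2\int\chi\psi_i\dif\nu\Bigr).
\]
Writing $\psi_{ij}=\chi\psi_i\psi_j$ for $i\in I_l$ and $j\in I_{l+1}$, we have
\[
Y_{l+1}-Y_l=\sum_{i,j}\Bigl[2(g_j-g_i)\cdot\Bigl(\cT(\psi_{ij})-g_j\int\psi_{ij}\dif\nu\Bigr)+|g_j-g_i|^2\int\psi_{ij}\dif\nu\Bigr].
\]
A term vanishes unless $B^i$ meets $B^j$ and $\nu(4B^j)>0$. In that case $4B^j\subset4B^i$. By Lemmas~\ref{lemmaNeighbours} and~\ref{lemmaStress} and the choice of $x_i$ and $x_j$, the term is
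\[
\lesssim\int_{4B^i}\bigl(W_{l-1}^2+W_l^2+W_{l+1}^2+\bar\alpha(\cdot,r_{l+1})^2\bigr)\dif\nu.
\]
Each $i$ occurs a bounded number of times, and $|Y_1|\lesssim\|\nu\|$. Hence \eqref{eqSquare} gives $Y_l\le C\|\nu\|$ for every $l$.

Let $\xi_l=\xi(\cdot,r_l)$. Then $|\xi_l|\lesssim l$, and $|g_i-\xi_l|\lesssim1$ on each $4B^i$ of positive measure. Lemma~\ref{lemmaStress} gives
\[
\Bigl|\cT(\chi\psi_i)-g_i\int\chi\psi_i\dif\nu\Bigr|\lesssim\int_{4B^i}(\chi+r_l)\dif\nu.
\]
It follows that
\[
Y_l\ge\frac12\int\chi|\xi_l|^2\dif\nu-C\int\chi|\xi_l|\dif\nu-C\|\nu\|,
\]
and so $\int\chi|\xi_l|^2\dif\nu\lesssim\|\nu\|$. Let $\Xi$ be a weak limit point of $(\xi_l)$ in $L^2(\nu\lfloor_{B_{5/8}})$, extended by zero. Given $\psi\in C_c^\infty(B_{5/8})$, we apply Lemma~\ref{lemmaStress} to the functions $\psi\psi_i$ and let $l\to\infty$ to get
\[
\Bigl|\cT(\psi)-\int\psi\,\Xi\dif\nu\Bigr|\lesssim\int|\psi|\dif\nu.
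\]

Let now $x\in B_{1/2}\cap\supp\nu$ and let $R\le1/2500$ be a doubling radius of $\nu$ at $x$. We use the lemma with $4B=B_R(x)$ and a nonnegative bump $\psi$ equal to $1$ on $B_{R/8}(x)$. Together with the last inequality, it yields
\[
|\xi(x,R)|\lesssim1+\fint_{B_R(x)}|\Xi|\dif\nu.
\]
By \eqref{eqNonDoubling}, $\sup_r|\xi(x,r)|\lesssim1+\mathcal M_\nu\Xi(x)$ for $\nu$-almost every $x\in B_{1/2}$, where $\mathcal M_\nu$ is the centered maximal operator. Since $\mathcal M_\nu$ is bounded in $L^2(\nu)$, the proposition follows.
\end{proof}

\section{Existence of a touching point}\label{sectionTouching}

We keep the constants $M$ and $\delta$. In the next statement $\mu$ and $\sigma$ may be mutually singular.

\begin{proposition}\label{propositionTouching}
There exists $K=K(d)$ with the following property. Let $F\in\mathcal F_\delta$ and let $v\in W^{1,2}(B_1)$ be continuous, with $|v|\le M$ and $-\Div a(\nabla v)=\mu\ge0$. Let $\sigma\ne0$ be a Jones--Wolff measure supported in $\overline B_{1/4}$, with $\mu(B_1)\le\frac12\|\sigma\|$. Then there is $z\in\supp\sigma$ such that
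\[
v(y)\ge v(z)-K|y-z|\quad\text{for every }y\in B_1.
\]
\end{proposition}

\begin{proof}
\emph{Step 1. An obstacle problem.} Since $\theta_\sigma\le1$, we have $\sigma\in W^{-1,2}$. Let $\varphi$ minimize the continuous convex functional
\[
\int_{B_1}F(\nabla\varphi)+\int(v-\varphi)^+\dif\sigma
\]
over $v+W_0^{1,2}(B_1)$. Then $-\Div a(\nabla\varphi)=\nu$, where $0\le\nu\le\sigma$, $\nu=\sigma$ on $\{\varphi<v\}$ and $\nu=0$ on $\{\varphi>v\}$. In particular, $\nu$ is a Jones--Wolff measure and $\varphi$ is continuous.

Testing the difference of the two equations with $(\varphi-v)^+$ gives $\varphi\le v$. By the minimum principle $\varphi\ge-M$, so Section~\ref{sectionSlopes} applies to $\varphi$. Testing with $\min\{(v-\varphi)/s,1\}$ and letting $s\to0$ gives
\begin{equation}\label{eqContact}
\sigma(\{\varphi<v\})\le\mu(B_1)\le\tfrac12\|\sigma\|.
\end{equation}

\emph{Step 2. A stopping radius.} By \eqref{eqZygmund}, there is $r_*\le1/8$ such that $\ex(x,r)\le M/2$ for $r\le r_*$. For $x\in\supp\sigma$, let $r(x)$ be the largest doubling radius $r\le r_*$ of $\sigma$ at $x$ such that
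\begin{equation}\label{eqStop}
\nu(B_r(x))\le\tfrac15\sigma(B_{r/8}(x)).
\end{equation}
We put $r(x)=0$ if there is none. Given a large $t$, call $x$ \emph{bad} if $|\xi(x,s)|>t$ for some $s\in(0,1/4]$ with $s\ge r(x)$.

For such $x$ and $s$, \eqref{eqNonDoubling} shows that there is a doubling radius in $(s,r_*]$, and that the smallest one, $r'$, satisfies $|\xi(x,r')|\ge t-C$. Hence $|\xi(y,r')|>t/2$ for every $y\in B_{r'}(x)$. As $r'>r(x)$, condition \eqref{eqStop} fails for $r'$, so $\sigma(B_{r'}(x))\lesssim\nu(B_{r'}(x))$. By the Besicovitch covering theorem and Proposition~\ref{propositionOwn}, the bad points have $\sigma$-measure at most $Ct^{-2}\|\sigma\|$.

We fix $t$ so that this is at most $\frac14\|\sigma\|$. By \eqref{eqContact}, there is $x\in\supp\sigma$ that is not bad and satisfies $\varphi(x)=v(x)$. With $r=r(x)$, we have
\begin{equation}\label{eqOsc}
\osc_{B_s(x)\cap B_1}\varphi\le C_2s\quad\text{for every }s>0\text{ with }s\ge r.
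\end{equation}

\emph{Step 3. Renormalization.} Suppose that $r>0$, and let $\sigma'$ be the restriction of $\sigma$ to $\{\varphi=v\}\cap B_{r/8}(x)$. Since $\nu=\sigma$ on $\{\varphi<v\}$, \eqref{eqStop} gives $\|\sigma'\|\ge\frac45\sigma(B_{r/8}(x))>0$. Thus $\nu(B_r(x))\le\frac14\|\sigma'\|$. Let $\ell$ be the affine function of slope $\xi=\xi(x,r)$ that realizes $\ex(x,r)$. Then
\[
v_1(y)=\frac2r(\varphi-\ell)(x+ry),\qquad F_1(\zeta)=4F(\xi+\zeta/2),\qquad\sigma_1=r^{-n}\sigma'(x+r\,\cdot)
\]
satisfy the assumptions of the proposition again. The point is that the amplitude has been doubled.

\emph{Step 4. Induction.} Let $K=2\max\{t,C_2\}$. We prove by induction on $j$ that, for all data as in the statement, there is $z\in\supp\sigma$ with
\begin{equation}\label{eqInduction}
v(y)\ge v(z)-K|y-z|-2^{1-j}M\quad\text{for every }y\in B_1.
\end{equation}
This is trivial for $j=0$. Assume it for $j$. If $r=0$, we take $z=x$ and use $v\ge\varphi$ and \eqref{eqOsc}. If $r>0$, the induction hypothesis for $(v_1,F_1,\sigma_1)$ provides $z\in\supp\sigma'$ such that
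\[
\varphi(y)\ge\varphi(z)-(t+K/2)|y-z|-2^{-j}M\quad\text{for every }y\in B_r(x).
\]
For $y\notin B_r(x)$, \eqref{eqOsc} gives $\varphi(y)\ge\varphi(z)-2C_2|y-z|$. Since $v\ge\varphi$ and $v(z)=\varphi(z)$, this proves \eqref{eqInduction} for $j+1$. We finally let $j\to\infty$, using the compactness of $\supp\sigma$.
\end{proof}

\section{Proof of Theorem~\ref{theoremWeak}}\label{sectionWeak}

Constants may now depend on $p$ as well, and $m_v$ denotes the Riesz measure of $v$. We use the interior $C^{1,\gamma}$ estimate for $p$-harmonic functions \cite{DiB,Le} and the following standard consequences of the weak Harnack and Caccioppoli inequalities \cite{HKM,KM}. There are $q_0>0$ and $q>1$ such that, if $u\ge0$ is $p$-superharmonic in $B_r$ and $0<s<1$, then
\begin{equation}\label{eqHarnack}
\begin{gathered}
\Bigl(\fint_{B_{sr}}u^{q_0}\Bigr)^{1/q_0}\le C_s\inf_{B_{sr}}u,\\
\Bigl(\fint_{B_{sr}}|V|^q\Bigr)^{1/q}+\frac{m_u(B_{sr})}{r^n}\le C_s\Bigl(\frac1r\inf_{B_{sr}}u\Bigr)^{p-1}.
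\end{gathered}
\end{equation}
Doubling radii now refer to a large $\Lambda=\Lambda(p)$, specified in the next proof.

\begin{lemma}\label{lemmaLocal}
For every $0<t\le1/4$ there exists $\epsilon>0$ with the following property. Let $v$ be $1$-Lipschitz and $p$-superharmonic in $B_r(x_0)$, and within $\epsilon r$ of an affine function of slope $\xi$, where $t\le|\xi|\le2$. Let $\sigma$ be a Jones--Wolff measure with arbitrarily small doubling radii at $x_0$, such that
\[
m_v(B_s(x_0))\le\epsilon\,\sigma(B_s(x_0))\quad\text{for every }s\le r.
\]
Then there is $x\in B_r(x_0)\cap\supp\sigma$ such that
\begin{equation}\label{eqCone}
v(y)\ge v(x)+\xi\cdot(y-x)-t|y-x|\quad\text{for every $y$ near $x$.}
\end{equation}
\end{lemma}

\begin{proof}
We take $x_0=0$ and let constants depend on $t$.

\emph{Step 1. Reduction to a doubling radius.} Suppose that $|v-\ell|\le\varepsilon_0s$ in $B_s$, where $\ell$ has slope $\xi'$ with $t/2\le|\xi'|\le3$ and $\varepsilon_0$ is small. Let $h$ be the $p$-harmonic replacement of $v$ in $B_s$. Then $|h-\ell|\le\varepsilon_0s$. By the $C^{1,\gamma}$ estimate and interpolation, $\sup_{B_{s/2}}|\nabla h-\xi'|\to0$ as $\varepsilon_0\to0$. So the equation for $h$ is uniformly elliptic in $B_{s/2}$. Testing with $v-h$, we get
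\begin{equation}\label{eqComparison}
\int_{B_{s/2}}|\nabla(v-h)|^2\lesssim\int_{B_s}(v-h)\dif m_v\lesssim s\,m_v(B_s).
\end{equation}
Since $\nabla(v-h)$ is bounded in $B_{s/2}$, Morrey's inequality gives, for each ball $B_\varrho(y)\subset B_{s/2}$,
\begin{equation}\label{eqMorrey}
\osc_{B_\varrho(y)}(v-h)\lesssim\varrho\Bigl(\fint_{B_\varrho(y)}|\nabla(v-h)|^2\Bigr)^{1/(d+1)}.
\end{equation}
Applying the uniformly elliptic $C^{1,\gamma}$ estimate to $h-\ell$, we obtain \eqref{eqDecay} for $v$, with the last term replaced by $C\theta_{m_v}(0,s)^{1/(d+1)}$.

Let $s_0\le r$ be the largest doubling radius. For $s_0\le s\le r$ we have $\theta_{m_v}(0,s)\lesssim\epsilon s/r$. By induction along a geometric sequence of radii down to $s_0$, the sum of the excesses is $\lesssim\epsilon^{1/(d+1)}$, and so is the variation of the slopes. After rescaling $s_0$ to $1$, we therefore have
\[
|v-\ell|\le\epsilon'\ \text{in }B_1,\qquad|\xi'-\xi|\le\epsilon',\qquad m_v(B_1)\le\epsilon'\sigma(B_{1/\Lambda}),
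\]
where $\xi'=\nabla\ell$ and $\epsilon'\to0$ as $\epsilon\to0$.

\emph{Step 2. Truncation of the gradient.} Let $0<t'\le t/2$, to be fixed before $\epsilon$, and set
\[
w(x)\vcentcolon=\min_{y\in\overline B_{1/2}}\bigl\{(v-\ell)(y)+t'|x-y|\bigr\},\qquad v'\vcentcolon=\ell+w.
\]
In $B_{1/3}$ we have $v'\le v$, $|w|\le\epsilon'$ and $|\nabla w|\le t'$, and the minimum is attained within distance $2\epsilon'/t'$ of $x$. Thus $v'$ is a continuous infimum of translates of $v$ plus constants, and is $p$-superharmonic there.

Let $h$ be the replacement of $v$ in $B_1$. For $\epsilon$ small, $|\nabla h-\xi'|\le t'/2$ in $B_{1/2}$. If $x\in B_{1/3}$, $v'(x)<v(x)$ and $y$ is a minimizer, then $(v-h)(x)-(v-h)(y)\ge t'|x-y|/2>0$. By \eqref{eqMorrey}, the maximal function of $|\nabla(v-h)|^2\mathbf 1_{B_{1/2}}$ is at least $c_{t'}$ at $x$. The maximal inequality and \eqref{eqComparison} give
\[
|\{v'<v\}\cap B_{1/3}|\le C_{t'}m_v(B_1).
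\]
Elsewhere $\nabla v'=\nabla v$ almost everywhere. Testing both equations with a cutoff, we conclude that
\begin{equation}\label{eqMass}
m_{v'}(B_{1/4})\le C_{t'}m_v(B_1)\le C_{t'}\epsilon'\sigma(B_{1/\Lambda}).
\end{equation}

\emph{Step 3. Normalization.} Let $F_p(\zeta)=|\zeta|^p/p$. Then $D^2F_p(\xi')=|\xi'|^{p-2}S^2$, where $S$ is symmetric with eigenvalues $1$ and $\sqrt{p-1}$. Choose $c_p$ and $\Lambda$ so that $c_pS(B_1)\subset B_{1/4}$ and $B_{1/\Lambda}\subset c_pS(B_{1/4})$. Put $\Theta=t'/(2K\|S^{-1}\|)$, $\widetilde v(z)=w(c_pSz)/(c_p\Theta)$ and
\[
\widetilde F(\zeta)=\frac{F_p(\xi'+\Theta S^{-1}\zeta)-F_p(\xi')-\Theta\nabla F_p(\xi')\cdot S^{-1}\zeta}{\Theta^2|\xi'|^{p-2}}.
\]
Then $-\Div\nabla\widetilde F(\nabla\widetilde v)$ is a constant multiple of the pullback of $m_{v'}$, and $|\nabla\widetilde v|\le R_0=R_0(d,p)$. As $t'\to0$, $\widetilde F\to|\zeta|^2/2$ in $C^3(B_{R_0+1})$, uniformly in $\xi'$. We fix $t'$ so small that $\widetilde F$ agrees on $\overline B_{R_0}$ with an element of $\mathcal F_\delta$.

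A fixed multiple of the pullback of $\sigma\lfloor_{B_{1/\Lambda}}$ is a Jones--Wolff measure. By \eqref{eqMass}, Proposition~\ref{propositionTouching} applies to it and to $\widetilde v$ when $\epsilon$ is small. We get $x\in\supp\sigma$ such that $w(y)\ge w(x)-\frac{t'}2|y-x|$ near $x$. If $v'(x)<v(x)$, then $w$ would decrease at rate $t'$ along the segment from $x$ to a minimizer. Hence $v'(x)=v(x)$, and \eqref{eqCone} follows from $v\ge v'$.
\end{proof}

\begin{lemma}\label{lemmaCompactness}
If a sequence of $1$-Lipschitz $p$-superharmonic functions converges locally uniformly, then the gradients converge locally in measure. Moreover, for every $\epsilon>0$ there is $\epsilon_1\in(0,1)$ with the following property: if $v$ is such a function in $B_{r/\epsilon_1}(x)$ and $m_v(B_{r/\epsilon_1}(x))\le\epsilon_1r^n$, then $v$ is within $\epsilon r$ of an affine function in $B_r(x)$.
\end{lemma}

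\begin{proof}
Let $v_j\to v$. The measures $m_{v_j}$ are locally uniformly bounded. We test the equation for $v_j$ with $v_j-v$ times a cutoff, and the first assertion follows from the strict monotonicity of $\zeta\mapsto|\zeta|^{p-2}\zeta$. If the second assertion failed, a limit of rescaled counterexamples would be a Lipschitz $p$-harmonic function in $\R^d$ that is not affine. This contradicts the $C^{1,\gamma}$ estimate on large balls.
\end{proof}

\begin{proposition}\label{propositionCones}
Let $u\ge0$ be $p$-superharmonic in $B_4$ and $\iota=\inf_{B_1}u$. For $k>0$, let $N_k$ be the set of $x\in B_1$ such that $u(y)+k|y-x|<u(x)$ for some $y\in\overline B_3$. Then, for every Jones--Wolff measure $\sigma$,
\[
\sigma(N_k)\lesssim(\iota/k)^{p-1}.
\]
\end{proposition}

\begin{proof}
By homogeneity we take $k=1$. Since $\sigma(B_1)\le1$, we may assume that $\iota$ is smaller than a constant of our choice. Let $\epsilon\le1/100$ be given by Lemma~\ref{lemmaLocal} for $t=1/4$, and $\epsilon_1$ by Lemma~\ref{lemmaCompactness}. Define
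\begin{equation}\label{eqInf}
v(x)\vcentcolon=\min_{y\in\overline B_3}\bigl\{u(y)+|x-y|\bigr\}.
\end{equation}
Then $N_1$ is the open set $\{v<u\}\cap B_1$. By \eqref{eqHarnack}, $0\le v\le s+C_s\iota$ in $B_2$ for every $0<s<1$. We may therefore assume that $v\le\epsilon\epsilon_1/2$ in $B_2$. As before, $v$ is $1$-Lipschitz and $p$-superharmonic in $B_2$. By \eqref{eqHarnack} again, $m_v(B_{3/2})\lesssim\iota^{p-1}$.

Suppose that some compact set $E\subset N_1$ satisfies $\sigma(E)>C_3m_v(B_{3/2})$, and replace $\sigma$ by $\sigma\lfloor_E$. If $C_3$ is large, the Besicovitch covering theorem provides a point $x_0\in E$ with arbitrarily small doubling radii and
\[
m_v(B_r(x_0))\le\min\{\epsilon,\epsilon_1^d\}\,\sigma(B_r(x_0))\quad\text{for every }r\le1/2.
\]
By Lemma~\ref{lemmaCompactness}, for each $r\le\epsilon_1/2$ the function $v$ is within $\epsilon r$ of an affine function in $B_r(x_0)$. Call its slope $\xi_r$. We may take $\xi_{\epsilon_1/2}=0$, and $|\xi_r-\xi_{r/2}|\le3\epsilon$. Since $v(x_0)<u(x_0)$, the function $v$ decreases at unit rate along a segment that starts at $x_0$. Thus $|\xi_r|\ge1-2\epsilon$ for small $r$.

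Hence $1/4\le|\xi_r|\le1/2$ for some $r$. Lemma~\ref{lemmaLocal} gives $x\in E$ with $v(y)\ge v(x)-\frac34|y-x|$ near $x$. This is impossible, because $v$ also decreases at unit rate along a segment that starts at $x$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theoremWeak}]
By scaling we take $R=1$. If $x\in B_1\setminus N_k$ and $r\le1$, then $u-u(x)+2kr$ is nonnegative in $B_{2r}(x)$ and equals $2kr$ at $x$. By \eqref{eqHarnack},
\begin{equation}\label{eqUniform}
\Bigl(\fint_{B_r(x)}|V|^q\Bigr)^{1/q}\le C_4k^{p-1}.
\end{equation}
The set in the statement is thus contained in $N_k$ when $C_4k^{p-1}=t$. We conclude by \eqref{eqDT} and Proposition~\ref{propositionCones}.
\end{proof}

\section{Proof of Theorem~\ref{theoremLebesgue}}\label{sectionLebesgue}

We first consider Lipschitz functions.

\begin{proposition}\label{propositionDifferentiable}
Let $v$ be $1$-Lipschitz and $p$-superharmonic in $B_2$. Let $\sigma$ be a Jones--Wolff measure on $B_1$ such that $\theta_\sigma(x,r)\to0$ as $r\to0$ for $\sigma$-almost every $x$. Then $v$ is differentiable $\sigma$-almost everywhere.
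\end{proposition}

\begin{proof}
For $0<t\le1/4$, let $E_t$ be the Borel set of points $x\in B_1$ at which \eqref{eqCone} holds for no vector $\xi$. We claim that $\sigma(E_t)=0$. Otherwise, by Egorov's theorem, there is a compact set $E\subset E_t$ of positive measure on which
\[
\sup_{s\le r}\theta_\sigma(x,s)+\int_0^r\beta_\sigma(x,s)^2\theta_\sigma(x,s)\frac{\dif s}s\to0\quad\text{uniformly as }r\to0.
\]
Let $\sigma'=\sigma\lfloor_E$. Choose $x_0\in E$ at which $\sigma'$ has arbitrarily small doubling radii and $m_v(B_r(x_0))/\sigma'(B_r(x_0))$ stays bounded as $r\to0$. For every $N$, the measure $N\sigma'\lfloor_{B_r(x_0)}$ is a Jones--Wolff measure once $r$ is small. Indeed, scales below $r$ are handled by the uniform convergence, and larger scales by $\beta^2\le\theta$ and the bound on the total mass.

The measure $m_v$ has zero $n$-dimensional density at $x_0$. By Lemma~\ref{lemmaCompactness}, $v$ is within $o(r)$ of an affine function of slope $\xi_r$ in $B_r(x_0)$. Since \eqref{eqCone} fails at $x_0$ with $\xi=0$, we have $\limsup_{r\to0}|\xi_r|\ge t$. We apply Lemma~\ref{lemmaLocal} with $t/2$ and the measure $N\sigma'\lfloor_{B_r(x_0)}$, choosing first $N$ large and then a small $r$ with $|\xi_r|\ge t/2$. It gives a point of $E$ that satisfies \eqref{eqCone}, a contradiction.

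Consequently, $\sigma$-almost every $x$ belongs to none of the sets $E_{1/j}$ and is a point of zero density of $m_v$. At such a point, every limit of $(v(x+r\,\cdot)-v(x))/r$ as $r\to0$ is linear, by Lemma~\ref{lemmaCompactness}. By \eqref{eqCone}, the slopes of these limits lie in a ball of radius $1/j$ for every $j$. The limit is therefore unique, which means that $v$ is differentiable at $x$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theoremLebesgue}]
Let $E\subset\Omega$ be compact with $\kappa(E)>0$. We have to find a Lebesgue point of $V$ in $E$. A nonzero measure in the definition of $\kappa(E)$ has bounded $n$-dimensional density ratios, and they tend to zero almost everywhere; see Section~4 of \cite{CPV}. By \eqref{eqDT}, the set $E$ carries a nonzero Jones--Wolff measure $\sigma$ with zero density $\sigma$-almost everywhere.

After localizing, rescaling and adding a constant to $u$, we may assume that $\sigma$ is carried by $B_1$ and that $u\ge0$ in $B_4\subset\Omega$. We multiply $u$ by a small positive constant. Then, by Proposition~\ref{propositionCones} and its proof, $\sigma(N_{1/2})<\|\sigma\|$ and the function $v$ in \eqref{eqInf} is $p$-superharmonic in $B_2$. By Proposition~\ref{propositionDifferentiable}, $v$ is differentiable at some $x\in E\cap B_1\setminus N_{1/2}$. At this point $v(x)=u(x)$ and $v(y)\ge v(x)-\frac12|y-x|$. Thus $\xi\vcentcolon=\nabla v(x)$ satisfies $|\xi|\le1/2$.

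By Lemma~\ref{lemmaCompactness}, $\nabla v(x+r\,\cdot)\to\xi$ in measure on $B_1$ as $r\to0$. On the open set $\{v<u\}$ we have $|\nabla v|=1$ almost everywhere, so this set has Lebesgue density zero at $x$. On its complement $\nabla u=\nabla v$ almost everywhere. It follows that $V(x+r\,\cdot)\to|\xi|^{p-2}\xi$ in measure. By \eqref{eqUniform} these fields are bounded in $L^q(B_1)$ with $q>1$, so they converge in $L^1(B_1)$. Hence $x$ is a Lebesgue point of $V$, and $\widehat V(x)=|\xi|^{p-2}\xi$.
\end{proof}

\end{document}
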